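# Finite memory limit and transversal fluctuations for planar random walks avoiding their convex hull

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar random walk which is forbidden to enter the convex hull of its past, and its variant which only remembers the origin and its last $k$ steps. We prove that the speed of the second walk converges to the speed of the first, at a polynomial rate in $k$. This settles the planar case of a conjecture of Comets, Menshikov and Wade. We also show that the hull of the walk with infinite memory has width $\mathcal O(n^{1-\delta})$ almost surely, for some $\delta>0$. The proofs combine martingale inequalities with a monotone coupling of rejection samplers.

## 1. Introduction

The rancher is a random walk in the plane which is repelled by its whole trajectory. It was introduced by Angel, Benjamini and Virág [1]. The walker drags a fence around the convex hull of the points it has visited, and it never steps inside the fence. The edges of the hull can be arbitrarily long, so the next step may depend on the very remote past.

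The model is defined as follows. Set $x_0=0$. Given $x_0,\ldots,x_n$, the point $x_{n+1}$ is uniform on the unit circle around $x_n$, subject to
$$
[x_n,x_{n+1}]\cap \operatorname{int}\operatorname{conv}\{x_0,\ldots,x_n\}=\emptyset .
$$
It is proved in [1] that $\limsup \|x_n\|/n>0$, and it is conjectured there that the walk has a limiting speed and a limiting direction. Let $w_n$ be the largest distance from $x_0,\ldots,x_n$ to the line through $0$ and $x_n$. Simulations led to the further conjecture that $w_n$ is of order $n^{3/4}$. Zerner [8] later proved that $\liminf\|x_n\|/n>0$, with an exponential deviation bound.

A number of related models have been studied. We refer to Beffara, Friedli and Velenik [3] for the prudent walk, and to Comets, Menshikov, Volkov and Wade [4] for walks interacting with their centre of mass. Closest to our subject, Comets, Menshikov and Wade [5] considered the walk in $\mathbb R^d$, with steps uniform in the unit ball, which only avoids $\operatorname{conv}\{0,x_{n-k},\ldots,x_n\}$. They proved that it has a limiting direction and a deterministic speed $v_{d,k}$. Their Conjecture 1.4 states that $v_{d,k}$ tends, as $k\to\infty$, to the speed of the walk with infinite memory. Their renewal events have a probability which is exponentially small in $k$, so they give no control on this limit.

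Our aim is to prove this conjecture for $d=2$, with a polynomial rate. We do not assume that the walk with infinite memory has a speed or a direction. Both are obtained along the way, in the quantitative form
$$
x_n=nv\,(\cos\Theta,\sin\Theta)+\mathcal O(n^{1-\delta})\qquad\text{a.s.}
$$
In particular, $w_n=\mathcal O(n^{1-\delta})$. We know of no published upper bound on $w_n$ with an exponent less than one. We do not reach the exponent $3/4$, and our method is restricted to the plane.

We borrow the computation of the drift from [1, 8]. The construction of the walk by rejection sampling also appears in [8]. Driving two processes by the same randomness, and counting their disagreements, is a classical method for attractive particle systems, see Liggett [7]. It applies here because the rejection sampler preserves an order on normal directions.

Section 2 presents the walks and our hypotheses, and Section 3 constructs them by rejection sampling. The coupling is described in Section 4. Section 5 contains the main results, which are proved in Sections 6 to 10. Three lemmas are established in the appendices.

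## 2. Random walks avoiding their convex hull

Let $e_\theta=(\cos\theta,\sin\theta)$. The height of $x\in\mathbb R^2$ above the line of direction $\beta$ is
$$
h_\beta(x)=\langle x,e_{\beta+\pi/2}\rangle=-\langle x,e_{\beta-\pi/2}\rangle .
$$
We shall often use that $|h_\beta(x)-h_{\gamma}(x)|\le|\beta-\gamma|\,\|x\|$. The steps are built from a random vector $u$, on which we make the following hypotheses.

**(H.1)** The law of $u$ is invariant under rotations, and $0<\|u\|\le 1$ a.s.

**(H.2)** There is $C>0$ such that $\mathbb P(|\langle u,e_0\rangle|\le x)\le Cx$ for all $x>0$.

**Remark 2.1.** Both hypotheses hold for the uniform law on the circle, used in [1, 8], and for the uniform law on the disc, used in [5]. Under **(H.1)**, the argument of $u$ is uniform and independent of $\|u\|$. Hence the law of $u$ is also invariant under reflections.

Let $k\in\{1,2,\ldots\}\cup\{\infty\}$. The walk with memory $k$ starts from $x_0=0$. Given the past, $x_{n+1}-x_n$ has the law of $u$, conditioned on the segment $[x_n,x_n+u]$ missing the interior of
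$$
\operatorname{conv}\bigl(\{0\}\cup\{x_i:\ \max(0,n-k)\le i\le n\}\bigr).
$$
Up to null sets, this is the definition of [1] when $k=\infty$ and that of [5] when $k<\infty$.

We shall need Theorem 1.1 of [5] in dimension two. If $k<\infty$ and $u$ is uniform on the unit disc, there are a constant $v_k>0$ and a random angle $\Theta_k$ such that
$$
\lim_{n\to\infty}\frac{x_n}{n}=v_k\,e_{\Theta_k}\qquad\text{a.s.}\tag{2.1}
$$
We also use the Azuma–Hoeffding inequality [2, 6]. A supermartingale $(M_t)$ with $M_0=0$ and increments bounded in absolute value by $b$ satisfies, for all $x>0$,
$$
\mathbb P\Bigl(\max_{r\le t}M_r\ge x\Bigr)\le \exp\Bigl(-\frac{x^2}{2tb^2}\Bigr).\tag{2.2}
$$
Throughout, $c$ and $C$ are positive constants which depend only on the law of $u$ and may change from line to line.

## 3. Rejection sampling

Let $(u_t)_{t\ge1}$ be independent copies of $u$, called proposals. Let $(\mathcal F_t)$ be their natural filtration, and set $\ell_t(\theta)=\langle u_t,e_\theta\rangle$. We define a delayed walk $(X_t)$ which examines one proposal at a time, and we write $\Delta X_t=X_t-X_{t-1}$.

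Set $X_0=0$. Let $\mathcal K_t$ be the convex hull of the origin, of $X_t$, and of the starting points of the last $k$ moves. An angle $\theta$ is a *normal* at time $t$ if $\langle X_t-y,e_\theta\rangle\ge0$ for all $y\in\mathcal K_t$. We put $\Delta X_t=u_t$ if $\ell_t(\theta)>0$ for some normal $\theta$ at time $t-1$, and $\Delta X_t=0$ otherwise.

A proposal is thus rejected exactly when it lies in the tangent cone of the hull, which has conditional probability at most $1/2$. Therefore $X_t=x_{\nu_t}$, where $\nu_t$ is the number of moves up to time $t$ and $(x_n)$ is the walk with memory $k$.

A normal $\theta$ at time $t-1$ such that $\langle\Delta X_t,e_\theta\rangle\ge0$ remains a normal at time $t$. By induction, the normals at time $t\ge1$ form a closed arc whose length belongs to $(0,\pi]$. We lift these arcs to real intervals
$$
I_t=[\theta_t^-,\theta_t^+]
$$
in such a way that
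$$
\{\theta\in I_{t-1}:\ \langle\Delta X_t,e_\theta\rangle\ge0\}\subset I_t .\tag{3.1}
$$
In particular, consecutive intervals always meet. The proposal $u_{t+1}$ is accepted when its argument lies in $(\theta_t^--\pi/2,\theta_t^++\pi/2)$. With $\mu=\mathbb E\|u\|$, integration over this arc gives
$$
\mathbb E[\Delta X_{t+1}|\mathcal F_t]=\frac{\mu}{2\pi}\bigl(e_{\theta_t^-}+e_{\theta_t^+}\bigr).\tag{3.2}
$$

We shall compare $(X_t)$ with walks whose initial hull is an infinite wedge. Let $\beta\in\mathbb R$ and $0<\alpha\le\pi/2$. The *wedge walk of type* $(\beta,\alpha)$ starts from $Y_0=0$, and its normals are
$$
I_0=\Bigl[\beta+2\alpha-\frac\pi2,\ \beta+\frac\pi2\Bigr],\qquad
I_t=\{\theta\in I_0:\ \langle Y_t-Y_r,e_\theta\rangle\ge0\ \text{ for all } r\le t\}.
$$
It accepts proposals by the same rule, so (3.1) and (3.2) hold for it. Its initial hull is the wedge $\{-re_\phi:\ r\ge0,\ \beta\le\phi\le\beta+2\alpha\}$. Its coordinates along and across the bisector are
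$$
S_t=\langle Y_t,e_{\beta+\alpha}\rangle,\qquad Z_t=h_{\beta+\alpha}(Y_t).
$$
The law of $(S_t,Z_t)_{t\ge0}$ does not depend on $\beta$, and it is unchanged when $Z$ is replaced by $-Z$.

We call $t$ a *record time* if $\theta_t^-=\theta_0^-$, that is, if $h_{\beta+2\alpha}(Y_t)=\min_{r\le t}h_{\beta+2\alpha}(Y_r)$. For an integer $L\ge1$, let $\rho(L)$ be the first record time which is at least $L$.

## 4. Coupling approach

The coupling only uses three properties of the normals. Let $J$ be a compact interval of length less than $2\pi$. Consider points $X_t$ and nonempty intervals $I_t=[\theta^-_t,\theta_t^+]\subset J$, for $0\le t\le n$. This sequence is *admissible* for $u_1,\ldots,u_n$ if the following conditions hold.

(a) $\Delta X_t=u_t$ if $\ell_t$ is positive somewhere on $I_{t-1}$, and $\Delta X_t=0$ otherwise.

(b) If $\theta\in I_t$, then $\langle X_t-X_r,e_\theta\rangle\ge0$ for all $0\le r\le t$.

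(c) If $r\le t$, $\theta\in I_r$ and $\langle X_t-X_q,e_\theta\rangle\ge0$ for all $r\le q\le t$, then $\theta\in I_t$.

**Lemma 4.1.** *Consider the delayed walk with memory $k$, and let $s\ge1$ and $1\le n\le k$. If $I_t\subset J$ for $s<t\le s+n$, then $(X_{s+t},I_{s+t}\cap J)_{0\le t\le n}$ is admissible for $u_{s+1},\ldots,u_{s+n}$. The same is true for a wedge walk, for all $s\ge0$ and $n\ge1$.*

**Proof :** The interval $I_s$ meets $I_{s+1}$, hence it meets $J$. By (3.1), any $\theta\in I_s$ with $\ell_{s+1}(\theta)>0$ belongs to $I_{s+1}\subset J$. This gives (a) at the first step, and (a) holds by definition at the other steps. Property (b) holds because $n\le k$. For (c), note that $\mathcal K_t$ is contained in the convex hull of $\mathcal K_r$ and $X_r,\ldots,X_t$, and that $J$ contains at most one lift of each direction. For a wedge walk, (b) and (c) follow from the definition of $I_t$. $\Box$

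**Lemma 4.2.** *Assume that each of $\ell_1,\ldots,\ell_n$ has at most one zero in $J$. Let $(X_t,[\theta_t^-,\theta_t^+])$ and $(Y_t,[\phi_t^-,\phi_t^+])$ be admissible for the same proposals, with*
$$
\theta_t^+\le\phi_0^+\quad\text{and}\quad\theta_0^-\le\phi_t^-\qquad\text{for all } 0\le t\le n.\tag{4.1}
$$
*Then, for all $0\le t\le n$,*
$$
\theta_t^-\le\phi_t^-\qquad\text{and}\qquad\theta_t^+\le\phi_t^+.\tag{4.2}
$$
*Moreover, for all $1\le t\le n$ and $\theta\in J$, the vector $d_t=\Delta Y_t-\Delta X_t$ satisfies*
$$
\langle d_t,e_\theta\rangle\ge0\ \text{ if }\theta\ge\phi_t^+,\qquad
\langle d_t,e_\theta\rangle\le0\ \text{ if }\theta\le\theta_t^-.\tag{4.3}
$$

**Proof :** See Appendix A. $\Box$

In our applications, $(Y_t)$ is a wedge walk of type $(\beta,\alpha)$. Condition (4.1) then reads
$$
\theta_0^-\le\beta+2\alpha-\frac\pi2\qquad\text{and}\qquad\theta_t^+\le\beta+\frac\pi2\quad\text{for all }t\le n.
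$$
Taking $\theta=\beta+\pi/2$ in (4.3), we get $h_\beta(d_t)\ge0$. We mostly work in $J_\beta=[\beta-\pi/2,\beta+\pi/2]$. For fixed $\beta$, each $\ell_t$ has almost surely exactly one zero in $J_\beta$.

## 5. Main results

Everything rests on the fact that a wedge walk follows its bisector after a time which is only polynomial in $1/\alpha$. For $j\ge0$, let
$$
\alpha_j=\frac\pi2\Bigl(\frac23\Bigr)^j .
$$

**Proposition 5.1.** *Under* **(H.1)**, *there are $0<\varepsilon<1/3$ and an integer $\kappa\ge12/\varepsilon^2$ with the following property. Set $T_j=\kappa^{j+1}$, and let $(Y_t)$ be a wedge walk of type $(\beta,\alpha)$ with $\alpha=\alpha_j$. There is a function $V\ge0$ of its path such that $\mathbb E[\exp(V/T_j)]\le2$ and, for all $t\ge0$, $\gamma\in[\alpha/3,\alpha]$ and $L\ge1$,*
$$
|Z_t|\le\alpha(V+\varepsilon t),\tag{5.1}
$$
$$
h_{\beta+\alpha+\gamma}(Y_t)\le\alpha(V-\varepsilon t),\tag{5.2}
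$$
$$
\rho(L)\le3(L+V)/\varepsilon.\tag{5.3}
$$

Our exponents are
$$
\delta_0=\frac{\log(3/2)}{2\log\kappa}<\frac12\qquad\text{and}\qquad\delta=\frac{\delta_0^2}{20}.
$$
With this choice,
$$
\frac1{T_j}\le\alpha_j=\frac{3\pi}{4}\,T_j^{-2\delta_0}.\tag{5.4}
$$
The first theorem bounds the transversal fluctuations.

**Theorem 5.1.** *Under* **(H.1)**, *for the walk with infinite memory, there is an angle $\Theta$, uniform modulo $2\pi$, such that*
$$
h_\Theta(x_n)=\mathcal O(n^{1-\delta_0})\qquad\text{and}\qquad\frac{x_n}{\|x_n\|}=e_\Theta+\mathcal O(n^{-\delta_0})\qquad\text{a.s.}\tag{5.5}
$$
*Consequently,*
$$
w_n=\mathcal O(n^{1-\delta_0})\qquad\text{a.s.}\tag{5.6}
$$

The second theorem deals with the longitudinal motion.

**Theorem 5.2.** *Under* **(H.1)** *and* **(H.2)**, *there is a constant $v>0$ such that the walk with infinite memory satisfies*
$$
x_n=nv\,e_\Theta+\mathcal O(n^{1-\delta})\qquad\text{a.s.}\tag{5.7}
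$$

The third theorem proves Conjecture 1.4 of [5] in the plane.

**Theorem 5.3.** *Let $u$ be uniform on the unit disc. The speeds in (2.1) and (5.7) satisfy, for all $k\ge1$,*
$$
|v_k-v|\le Ck^{-\delta_0/4}.\tag{5.8}
$$

**Remark 5.2.** The exponent $\delta_0$ given by our proof is very small, and we have not computed it. The conjectured exponent $3/4$ for $w_n$ is not proved here. Neither is the convergence of $v_{d,k}$ for $d\ge3$.

Section 6 gives an a priori lower bound on the speed. Proposition 5.1 is proved in Section 7, and the three theorems in Sections 8, 9 and 10.

## 6. Linear growth for the delayed walks

For steps on the unit circle and infinite memory, the first part of the next lemma is essentially the theorem of Zerner [8]. We need a bound which is uniform over all wedges, so we give a separate proof.

**Lemma 6.1.** *Under* **(H.1)**, *there is $0<c_0<1$ such that, for the delayed walk with infinite memory and for every wedge walk,*
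$$
\mathbb P(\|X_t\|\le3c_0t)\le Ce^{-ct}.\tag{6.1}
$$
*In addition, for every wedge walk, $D=\sup_{t\ge0}(c_0t-S_t-|Z_t|)$ satisfies*
$$
\mathbb P(D>x)\le Ce^{-cx}.\tag{6.2}
$$

**Proof :** For the walk with infinite memory, let $\mathcal D$ consist of the six multiples of $\pi/3$ modulo $2\pi$. For a wedge walk, let $\mathcal D$ consist of four equally spaced points of $I_0$, including its endpoints, or of the single point of $I_0$ if $\alpha=\pi/2$. In both cases, consecutive points of $\mathcal D$ are at most $\pi/3$ apart. Put
$$
H_t=\sum_{\theta\in\mathcal D}\max_{r\le t}\langle X_r,e_\theta\rangle,\qquad
q_t(\theta)=\max_{r\le t}\langle X_r-X_t,e_\theta\rangle .
$$
Let $Q_t=0$ if some point of $\mathcal D$ is a normal at time $t$. Otherwise, $I_t$ lies in the gap between two consecutive points $\theta,\theta'$ of $\mathcal D$, and we set $Q_t=\min(q_t(\theta),q_t(\theta'))$.

We claim that $|Q_{t+1}-Q_t|\le1$. Recall that $I_t$ meets $I_{t+1}$. If one of them lies in a gap, the other lies in the same gap or contains one of its endpoints. Hence $Q_t$ and $Q_{t+1}$ are both given by the minimum attached to that gap. The claim follows, since each $q_t(\theta)$ has increments bounded by one.

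Set $\lambda=2\pi/\mu$ and $\Phi_t=\lambda H_t-Q_t$. If some $\theta\in\mathcal D$ is a normal at time $t$, then $\Delta H_{t+1}\ge\max(\ell_{t+1}(\theta),0)$, whose mean is $\mu/\pi$. Thus $\mathbb E[\Delta\Phi_{t+1}|\mathcal F_t]\ge1$. Otherwise, choose an endpoint $\theta$ of the gap such that $Q_t=q_t(\theta)$. Then
$$
\Delta Q_{t+1}\le\Delta H_{t+1}-\langle\Delta X_{t+1},e_\theta\rangle,
$$
and (3.2) yields
$$
\mathbb E[\Delta\Phi_{t+1}|\mathcal F_t]\ge\frac{\mu}{2\pi}\cdot2\cos\frac\pi3=\frac1\lambda .
$$
By (2.2), $\Phi_t\ge t/(2\lambda)$ outside an event of probability $e^{-ct}$. In that case $\max_{r\le t}\|X_r\|\ge H_t/6\ge t/(12\lambda^2)$.

Every normal $\theta$ at time $t$ satisfies $\langle X_t,e_\theta\rangle\ge0$. By (3.2) and convexity, $(\|X_t\|)$ is therefore a submartingale. We apply (2.2) to its decrease on $[r,t]$ and sum over $r\le t$. This gives (6.1) with $3c_0=1/(24\lambda^2)$.

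For a wedge walk, $(S_t)$ is also a submartingale by (3.2), so $\mathbb P(S_t\le-c_0t)\le e^{-ct}$. If $S_t>-c_0t$ and $\|Y_t\|>3c_0t$, then $S_t+|Z_t|>c_0t$. On $\{D>x\}$, this last inequality fails for some $t\ge x/2$. Summing over such $t$ gives (6.2). $\Box$

## 7. Proof of Proposition 5.1

We use the norm $\|\xi\|_*=\inf\{s>0:\ \mathbb E[\exp(|\xi|/s)]\le2\}$. By rotation, we may assume that $\beta=-\alpha$, so that $Z_t=h_0(Y_t)$. Set
$$
\varepsilon=\frac{c_0}{15},\qquad U=\sup_{t\ge0}\Bigl(\frac{|Z_t|}{\alpha}-\varepsilon t\Bigr),\qquad V=2U+D.
$$

**Proof of results (5.1) to (5.3).** The first bound is immediate. For $\gamma\in[\alpha/3,\alpha]$, we have $\alpha/5\le\sin\gamma\le\alpha$. Since $S_t\ge c_0t-|Z_t|-D$,
$$
h_\gamma(Y_t)\le|Z_t|-S_t\sin\gamma\le2|Z_t|+\alpha D-\frac{\alpha c_0t}{5}\le\alpha(V-\varepsilon t),
$$
which is (5.2).

Next, suppose that some $W\ge0$ satisfies, for all $t\geq 0$,
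$$
|Z_t|\le\alpha(W+t)\qquad\text{and}\qquad h_\alpha(Y_t)\le\alpha(W-\varepsilon t).\tag{7.1}
$$
Then $h_\alpha(Y_r)\ge-\alpha(W+2L)$ for $r\le L$, while $h_\alpha(Y_t)<-\alpha(W+2L)$ for $t>2(L+W)/\varepsilon$. For such $t$, there is a record time in $(L,t]$. Consequently,
$$
\rho(L)\le3(L+W)/\varepsilon.\tag{7.2}
$$
The choice $W=V$ gives (5.3).

**Proof of the exponential moment.** Let $\Gamma_j$ be the value of $\|V\|_*$ when $\alpha=\alpha_j$. By (6.2), $\|D\|_*\le C$ for all $j$. If $\alpha=\pi/2$, there is a single normal, so $(Z_t)$ is a centred random walk with bounded steps. Hence $\Gamma_0<\infty$ by (2.2). It remains to show that
$$
\Gamma_j\le C(1+\Gamma_{j-1}),\tag{7.3}
$$
as this implies $\Gamma_j\le\kappa^{j+1}$ for $\kappa$ large enough. Let $j\ge1$ and $\alpha=\alpha_j$.

*Step 1: comparison with a wider wedge.* Let $(Y'_t)$ be the wedge walk of type $(-\alpha,3\alpha/2)$ driven by the same proposals as $(Y_t)$, and let $V'$ be its variable. Its bisector has direction $\alpha/2$, and $\|V'\|_*=\Gamma_{j-1}$. We apply Lemma 4.2 in $J_0$, and we take $\theta=\pi/2$ and $\theta=\alpha-\pi/2$ in (4.3). This gives
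$$
h_0(Y_t)\le h_0(Y'_t)\qquad\text{and}\qquad h_\alpha(Y_t)\le h_\alpha(Y'_t).
$$
We now use (5.1) for $Y'$, and (5.2) for $Y'$ with $\gamma=\alpha/2$. We obtain
$$
Z_t\le\frac{3\alpha}2(V'+\varepsilon t)+\frac{\alpha t}2\qquad\text{and}\qquad h_\alpha(Y_t)\le\frac{3\alpha}2(V'-\varepsilon t).
$$
The same argument with the reflected proposals bounds $-Z_t$ in terms of a copy $V''$ of $V'$. Therefore (7.1) holds with $W=3(V'+V'')/2$. Put $\tau=1+\lceil3\Gamma_{j-1}\rceil$. Then $\|W\|_*\le\tau$, and (7.2) implies that
$$
\|\rho(L)\|_*\le9L/\varepsilon\qquad\text{for all }L\ge\tau.\tag{7.4}
$$

*Step 2: restarting at record times.* Let $\sigma$ be a finite stopping time which is a record time of $Y$. Let $\widehat Y$ be the wedge walk of the same type driven by $u_{\sigma+1},u_{\sigma+2},\ldots$ It is independent of $\mathcal F_\sigma$. By Lemmas 4.1 and 4.2,
$$
Z_{\sigma+t}-Z_\sigma\le\widehat Z_t,\tag{7.5}
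$$
and $\sigma+t$ is a record time of $Y$ whenever $t$ is a record time of $\widehat Y$.

Given $L$, we start from $\sigma=0$, run the copy up to its own time $\rho(L)$, restart a new copy there, and so on. This cuts time into *$L$-blocks*. The stopped copies are independent and identically distributed, and each block ends at a record time of $Y$.

We first use $\tau$-blocks, with lengths $\rho_1,\rho_2,\ldots$ Let $L=M\tau$ for an integer $M$. As each $\rho_i\ge\tau$, we have $\rho(L)-L\le\max_{i\le M}\rho_i$. By (7.4) and Jensen's inequality,
$$
\mathbb E[\rho(L)-L]\le\frac{9\tau}{\varepsilon}\log(2M).
$$
We fix $M$, depending only on $\varepsilon$, such that the right-hand side is at most $\varepsilon L/2$.

Since $\rho(L)$ is a record time, $h_\alpha(Y_{\rho(L)}-Y_L)\le0$. Hence $Z_{\rho(L)}-Z_L\le\alpha(\rho(L)-L)$. Moreover, $\mathbb E[Z_L]=0$ by symmetry. It follows that
$$
\mathbb E[Z_{\rho(L)}]\le\alpha\varepsilon L/2.\tag{7.6}
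$$

*Step 3: conclusion.* We now use $L$-blocks, with $L=M\tau$. Let $(\xi_i,\zeta_i)$ be the values, for the $i$th copy, of
$$
\xi=\frac{Z_{\rho(L)}}{\alpha}-\varepsilon L\qquad\text{and}\qquad\zeta=\max_{t\le\rho(L)}\frac{|Z_t|}{\alpha}.
$$
By (7.1) and (7.4), both $\|\xi\|_*$ and $\|\zeta\|_*$ are at most $12L/\varepsilon$. By (7.6), $\mathbb E[\xi]\le-\varepsilon L/2$. From the inequality $e^x\le1+x+x^2e^{|x|}$, we find $a>0$, depending only on $\varepsilon$, such that
$$
\mathbb E[e^{a\xi/L}]\le1-\frac{a\varepsilon}4\qquad\text{and}\qquad\mathbb E[e^{a\zeta/L}]\le2 .
$$
If $t$ lies in block $i+1$, then $t\ge iL$, and (7.5) gives
$$
\frac{Z_t}{\alpha}-\varepsilon t\le\xi_1+\cdots+\xi_i+\zeta_{i+1}.
$$
Since $Z$ and $-Z$ have the same law,
$$
\mathbb E[e^{aU/L}]\le2\sum_{i\ge0}2\Bigl(1-\frac{a\varepsilon}4\Bigr)^i=\frac{16}{a\varepsilon}.
$$
Jensen's inequality yields $\|U\|_*\le CL\le C(1+\Gamma_{j-1})$, which proves (7.3). $\Box$

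## 8. Proof of Theorem 5.1

In this section, $k=\infty$. Set
$$
a_t=\theta_t^-+\frac\pi2\qquad\text{and}\qquad b_t=\theta_t^+-\frac\pi2 .
$$
We have $b_t\le a_t$, and $I_t\subset J_\beta$ if and only if $b_t\le\beta\le a_t$. We say that $t$ is a *crossing time* for $\beta$ if $b_t>\beta$ and there is $1\le s<t$ such that $a_s<\beta$ and $I_r\subset J_\beta$ for all $s<r<t$. A crossing is only possible when the hull is thin.

**Lemma 8.1.** *Under* **(H.1)**, *the following holds almost surely for all large $m$. If $\beta\in2\pi2^{-m}\mathbb Z$ and $t\le2^m$ is a crossing time for $\beta$, then*
$$
\max_{r\le t}|h_\beta(X_r)|\le C2^{m(1-\delta_0)}.
$$

**Proof :** Let $j$ be the largest integer such that $T_j\le2^{m/2}$. Consider the wedge walks of type $(\beta,\alpha_j)$ driven by $u_{s+1},u_{s+2},\ldots$, for $1\le s\le2^m$ and $\beta\in2\pi2^{-m}\mathbb Z$. There are $4^m$ of them, as only $\beta$ modulo $2\pi$ matters. Each one satisfies $\mathbb P(V>2^m)\le2\exp(-2^{m/2})$. By the Borel–Cantelli lemma, they all satisfy $V\le2^m$ for large $m$.

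Let $s<t$ be as in the definition of a crossing. Consecutive intervals meet and have length at most $\pi$. Hence $\beta-\pi/2\in I_s$ and $\beta+\pi/2\in I_t$. In other words, $X_s$ minimizes $h_\beta$ on $\mathcal K_s$, and $X_t$ maximizes it on $\mathcal K_t$. A strict new minimum at some time $r\in(s,t)$ would make $\beta-\pi/2$ an interior point of the arc of normals, which is excluded by $I_r\subset J_\beta$. Since $h_\beta(X_0)=0$, we get
$$
\max_{r\le t}|h_\beta(X_r)|\le h_\beta(X_t-X_s)\le1+h_\beta(X_{t-1}-X_s).
$$
If $t>s+1$, Lemmas 4.1 and 4.2 apply in $J_\beta$ on $[s,t-1]$, with the wedge walk $Y$ started at time $s$. Together with (5.1), they give
$$
h_\beta(X_{t-1}-X_s)\le h_\beta(Y_{t-1-s})\le\alpha_j(V+2t)\le3\alpha_j2^m .
$$
We conclude by (5.4). $\Box$

**Proof of result (5.5) of Theorem 5.1.** By (6.1), $\|X_t\|\ge3c_0t$ for all large $t$, almost surely. Fix a large $s$. For $\beta>a_s$, let $t(\beta)$ be the first time $t>s$ such that $b_t>\beta$. It is nondecreasing in $\beta$. When it is finite, it is a crossing time for $\beta$, as one sees by taking the last $r<t(\beta)$ such that $a_r<\beta$.

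The set $B_m$ of all $\beta>a_s$ such that $2^{m-1}<t(\beta)\le2^m$ is an interval, which is empty unless $2^m>s$. By Lemma 8.1, every $\beta\in B_m\cap2\pi2^{-m}\mathbb Z$ satisfies
$$
|\sin(\beta-\arg X_{2^{m-1}})|=\frac{|h_\beta(X_{2^{m-1}})|}{\|X_{2^{m-1}}\|}\le C2^{-m\delta_0}.
$$
For large $m$, the solutions of this inequality form intervals of length at most $C2^{-m\delta_0}$, separated by gaps longer than one. Therefore $B_m$ has length at most $C2^{-m\delta_0}$. Summing over $m$, we obtain the first of the inequalities
$$
\sup_{t\ge s}b_t\le a_s+C_1s^{-\delta_0},\qquad\inf_{t\ge s}a_t\ge b_s-C_1s^{-\delta_0},
$$
where $C_1$ is a constant. The second one follows by reflection.

There is thus a random $s_0$ such that $b_t-C_1t^{-\delta_0}\le a_s+C_1s^{-\delta_0}$ for all $s,t\ge s_0$. Let $\Theta$ be the supremum of the left-hand side over $t\ge s_0$. For all $t\ge s_0$,
$$
I_t\subset\Bigl[\Theta-\frac\pi2-C_1t^{-\delta_0},\ \Theta+\frac\pi2+C_1t^{-\delta_0}\Bigr].\tag{8.1}
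$$

For large $s$, put $\beta=\Theta+2C_1s^{-\delta_0}$. By (8.1), $\beta+\pi/2$ is never a normal after time $s$. Hence $h_\beta(X_t)$ reaches no new maximum after time $s$, and
$$
\max_{t\le2s}h_\Theta(X_t)\le\max_{t\le s}h_\Theta(X_t)+6C_1s^{1-\delta_0}.
$$
The same bound holds for $-h_\Theta$. Summing along powers of two, we find that for all large $t$,
$$
|h_\Theta(X_t)|\le Ct^{1-\delta_0}.\tag{8.2}
$$
In particular, $|\langle X_t,e_\Theta\rangle|\ge c_0t$ for large $t$. The steps are bounded, so the sign of $\langle X_t,e_\Theta\rangle$ is eventually constant. If it were negative, $\Theta+\pi$ would be a normal infinitely often, contrary to (8.1). Hence, for all large $t$,
$$
\langle X_t,e_\Theta\rangle\ge c_0t.\tag{8.3}
$$
Finally, $X_t=x_{\nu_t}$ with $c_0t\le\|X_t\|\le\nu_t\le t$ for large $t$. Thus (5.5) follows from (8.2) and (8.3). The law of $e_\Theta$ is uniform by rotation invariance.

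**Proof of result (5.6) of Theorem 5.1.** By (5.5), the line through $0$ and $x_n$ has a direction $\beta$ with $|\beta-\Theta|=\mathcal O(n^{-\delta_0})$. It only remains to note that $w_n\le\max_{i\le n}|h_\Theta(x_i)|+n|\beta-\Theta|$. $\Box$

## 9. Proof of Theorem 5.2

By Lemma 4.2, all disagreements between the walk and a dominating wedge walk push in the same transversal direction. If both walks have a small transversal displacement, they must agree on most proposals. We make this precise for finite and infinite memory at once.

Fix $j\ge0$, $\beta\in\mathbb R$ and an integer $m_0\ge1$. Set
$$
\alpha=\alpha_j,\quad T=T_j,\quad g=T^3,\quad N=T^4,\quad\eta=T^{-5},\quad J=\Bigl[\beta-\frac\pi2-\eta,\ \beta+\frac\pi2\Bigr].
$$
Assume that $N\le k\le\infty$. Let $\mathcal E$ be the event that all normals at all times $t\ge m_0$ belong to $J$ modulo $2\pi$. On $\mathcal E$, we shift all the lifts by one multiple of $2\pi$, so that $I_t\subset J$ for $t\ge m_0$.

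For $0\le i\le j$, let $\psi_i=\beta+2\alpha_i-\pi/2$. We use the following terms.

- A time is *$i$-low* if one of its normals lies in $[\beta-\pi/2-\eta,\psi_i]$ modulo $2\pi$. On $\mathcal E$ and for $t\ge m_0$, this means that $\theta_t^-\le\psi_i$, and every such $t$ is $0$-low.
- A time $t$ is *late* if there is no $j$-low time in $(t-g,t]$. We denote by $\Lambda_m$ the number of late times in $[m_0,m]$.
- A time $s$ is *regular* if, for each $i\le j$, the wedge walk of type $(\beta,\alpha_i)$ driven by $u_{s+1},u_{s+2},\ldots$ satisfies $V\le T^2$.

By Proposition 5.1,
$$
\mathbb P(s\text{ is not regular})\le2(j+1)e^{-T}.\tag{9.1}
$$

**Lemma 9.1.** *Under* **(H.1)**, *the following holds almost surely on $\mathcal E$. If $s\ge m_0$ is regular and $i$-low, there is an $i$-low time $s'\in(s,s+g]$. If moreover $i<j$ and $(s,s+g]$ contains no $(i+1)$-low time, one can choose $s'$ such that*
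$$
\langle X_{s'}-X_s,e_{\psi_{i+1}}\rangle\ge1.\tag{9.2}
$$

**Lemma 9.2.** *Under* **(H.1)** *and* **(H.2)**, *there are numbers $y_j$ and $p_j$, depending only on $j$ and on the law of $u$, with the following property. Let $m\ge\max(m_0,T^5)$ and*
$$
R_m=\alpha m+m_0+\Lambda_m+|h_\beta(X_m)|.
$$
*On $\mathcal E$, outside an event of probability at most $C\exp(-cm/T^{10})$,*
$$
|\langle X_m,e_\beta\rangle-my_j|+|\nu_m-mp_j|\le\frac{CR_m}{\sqrt\alpha}.\tag{9.3}
$$

**Proof :** See Appendices B and C. $\Box$

**Proof of result (5.7) of Theorem 5.2.** Let $k=\infty$. For large $m$, let $j=j(m)$ be the largest integer such that $T_j\le m^{\delta_0/20}$. Set $m_0=\lceil\alpha^3m\rceil$ and $m_1=\lceil\alpha m\rceil$. By (5.4), $\alpha$ tends to zero, $m_1\ge m_0\ge\sqrt m$, and $m^{-\delta_0/4}\le\eta\le\alpha$.

We apply the Borel–Cantelli lemma to the bounds in (9.1) and Lemma 9.2. Almost surely, for all large $m$ and all $\beta\in(2\pi/m)\mathbb Z$, every $s\le m$ is regular and the exceptional event of Lemma 9.2 does not occur. Choose such a $\beta$ in $[\Theta+\eta/4,\Theta+\eta/2]$. Since $m_0^{-\delta_0}=o(\eta)$, the event $\mathcal E$ occurs for large $m$ by (8.1).

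By (8.2) and (8.3), for large $m$,
$$
h_{\beta+2\alpha}(X_{m_1})\le Cm_1^{1-\delta_0}-c\alpha m_1<-m_0 .
$$
On the other hand, $h_{\beta+2\alpha}(X_t)\ge-m_0$ for $t\le m_0$. Hence $\psi_j$ is a normal at some time in $(m_0,m_1]$, and this time is $j$-low. By Lemma 9.1, there is no late time in $[m_1,m]$, so $\Lambda_m\le m_1$. In addition, $|h_\beta(X_m)|\le C\alpha m$ by (8.2). Thus $R_m\le C\alpha m$. Since $|\beta-\Theta|\le\alpha$, it follows from (9.3) that for all large $m$,
$$
\Bigl|\frac{\langle X_m,e_\Theta\rangle}m-y_{j(m)}\Bigr|+\Bigl|\frac{\nu_m}m-p_{j(m)}\Bigr|\le C\sqrt{\alpha_{j(m)}}.\tag{9.4}
$$

For each large $j$, there is $m$ such that $j(m)=j$ and $j(m+1)=j+1$. Between $m$ and $m+1$, the two ratios in (9.4) change by at most $2/m\le\alpha_j$. Hence $|y_{j+1}-y_j|+|p_{j+1}-p_j|\le C\sqrt{\alpha_j}$. The deterministic sequences $(y_j)$ and $(p_j)$ therefore have limits $y$ and $p$ and, after enlarging $C$, for all $j\ge0$,
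$$
|y_j-y|+|p_j-p|\le C\sqrt{\alpha_j}.\tag{9.5}
$$
By (5.4), $\sqrt{\alpha_{j(m)}}\le Cm^{-\delta}$. We deduce from (8.2), (9.4) and (9.5) that
$$
X_m=my\,e_\Theta+\mathcal O(m^{1-\delta})\qquad\text{and}\qquad\nu_m=mp+\mathcal O(m^{1-\delta})\qquad\text{a.s.}
$$
Moreover, $p\ge y\ge c_0$ by (8.3). Since $X_m=x_{\nu_m}$, we obtain (5.7) with $v=y/p$. $\Box$

## 10. Proof of Theorem 5.3

We may assume that $k\ge\kappa^4$. Let $j$ be the largest integer such that $T_j^4\le k$. We keep the notation of Section 9, with this fixed $j$. The almost sure statements below hold simultaneously for all rational $\beta$ and all integers $m_0$.

By (2.1), we can choose a rational $\beta\in(\Theta_k,\Theta_k+\eta)$ and an integer $m_0$ such that
$$
\arg X_t\in[\beta-\eta,\beta]\qquad\text{for all }t\ge m_0.\tag{10.1}
$$
The origin belongs to $\mathcal K_t$, so every normal is within $\pi/2$ of $\arg X_t$. Hence $\mathcal E$ occurs. The main point is to bound the density of late times.

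**Lemma 10.1.** *Almost surely on the event (10.1),*
$$
\limsup_{m\to\infty}\frac{\Lambda_m}{m}\le C\alpha .
$$

**Proof :** Let $G=(k+1)g$ and $i<j$. Suppose that $s\ge m_0$ is $i$-low and that all times in $[s,s+G]$ are regular. We claim that $(s,s+G]$ contains an $(i+1)$-low time.

Assume the contrary, and write $\psi=\psi_{i+1}$. Applying (9.2) $k+1$ times, we find $t\in(s,s+G]$ such that $\langle X_t-X_s,e_\psi\rangle\ge k+1$. Let $r\in(s,t]$ maximize $\langle X_r,e_\psi\rangle$ over $[s,t]$. Apart from the origin, every point remembered at time $r$ is one of $X_s,\ldots,X_r$ or lies within distance $k$ of $X_s$. Moreover, $\langle X_r,e_\psi\rangle\ge0$ by (10.1), because $\psi\in[\beta-\pi/2,\beta+\pi/6]$. Therefore $\psi$ is a normal at time $r$, and $r$ is $(i+1)$-low. This contradiction proves the claim.

Now let $t\ge m_0+jG$, and suppose that all times in $[t-jG,t]$ are regular. The time $t-jG$ is $0$-low. By the claim, $[t-jG,t]$ contains a $j$-low time. By Lemma 9.1, the last such time belongs to $(t-g,t]$, so $t$ is not late.

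Regularity of $s$ is a fixed function of $u_{s+1},u_{s+2},\ldots$ The ergodic theorem and (9.1) give
$$
\limsup_{m\to\infty}\frac{\Lambda_m}m\le2(jG+1)(j+1)e^{-T}.
$$
Since $j\le T$ and $k\le\kappa^4T^4$, the right-hand side is at most $C/T\le C\alpha$. $\Box$

**Proof of result (5.8) of Theorem 5.3.** By (10.1), $|h_\beta(X_m)|\le\eta m$ for $m\ge m_0$. Lemma 10.1 then gives $\limsup R_m/m\le C\alpha$. The exceptional probabilities in Lemma 9.2 are summable in $m$. Hence (9.3) and (9.5) imply that
$$
\limsup_{m\to\infty}\Bigl(\Bigl|\frac{\langle X_m,e_{\Theta_k}\rangle}m-y\Bigr|+\Bigl|\frac{\nu_m}m-p\Bigr|\Bigr)\le C\sqrt\alpha\qquad\text{a.s.}
$$
By (2.1), $\langle X_m,e_{\Theta_k}\rangle=v_k\nu_m+o(m)$, with $v_k\le1$. It follows that $|v_kp-y|\le C\sqrt\alpha$. We divide by $p$ and use (5.4) together with $T\ge k^{1/4}/\kappa$. This yields
$$
|v_k-v|\le CT^{-\delta_0}\le Ck^{-\delta_0/4}.\qquad\Box
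$$

## Appendix A. On the monotone coupling

**Proof of Lemma 4.2 :** Write $I_t=[\theta_t^-,\theta_t^+]$ and $I'_t=[\phi_t^-,\phi_t^+]$. Property (c) implies (3.1) for both sequences. With (a), it shows that consecutive intervals meet. The statement is unchanged if we reflect the plane, so that $\theta$ becomes $-\theta$, and exchange the two sequences. We use this symmetry twice.

We argue by induction on $t$. For $t=0$, (4.2) is contained in (4.1). Assume that (4.2) and (4.3) hold up to time $t-1$.

We first prove (4.3) at time $t$. If the two walks take the same decision, then $d_t=0$. By symmetry, it is enough to treat the case where only $Y$ moves, so that $d_t=u_t$. Choose $\psi\in I'_{t-1}$ such that $\ell_t(\psi)>0$. By the induction hypothesis and since $X$ rejects $u_t$,
$$
\theta_{t-1}^-\le\phi_{t-1}^-\le\psi\qquad\text{and}\qquad\ell_t(\theta_{t-1}^-)\le0.
$$
The unique zero of $\ell_t$ in $J$ thus belongs to $[\theta_{t-1}^-,\psi)$, and it is a simple zero. Within $J$, we therefore have $\ell_t>0$ on $[\psi,\infty)$ and $\ell_t\le0$ on $(-\infty,\theta_{t-1}^-]$. By (3.1), $\psi\in I'_t$ and $I_{t-1}\subset I_t$. Hence $\psi\le\phi_t^+$ and $\theta_t^-\le\theta_{t-1}^-$, which gives (4.3).

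We now prove (4.2) at time $t$. By symmetry, it is enough to show that $\theta_t^+\le\phi_t^+$. Suppose that $\theta=\theta_t^+>\phi_t^+$. By (4.1), there is a last time $r<t$ such that $\theta\le\phi_r^+$. The interval $I'_r$ meets $I'_{r+1}$, which lies to the left of $\theta$. Consequently $\theta\in I'_r$.

For $r<q\le t$, we have $\theta>\phi_q^+$, so $\langle d_q,e_\theta\rangle\ge0$ by (4.3). Together with property (b) for $X$, this gives
$$
\langle Y_t-Y_q,e_\theta\rangle\ge\langle X_t-X_q,e_\theta\rangle\ge0\qquad\text{for all }r\le q\le t.
$$
Property (c) for $Y$ then implies that $\theta\in I'_t$, a contradiction. $\Box$

## Appendix B. On the gaps between low times

**Proof of Lemma 9.1 :** If $I_t\not\subset J_\beta$ for some $t\in(s,s+g]$, then $\theta_t^-<\beta-\pi/2$, and $t$ is low at every level. The first assertion then holds and the second one is void. We may thus assume that $I_t\subset J_\beta$ for all $t\in(s,s+g]$.

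Let $Y$ be the wedge walk of type $(\beta,\alpha_i)$ driven by $u_{s+1},u_{s+2},\ldots$ Put $L=\lceil2T^2/\varepsilon\rceil$ and $\rho=\rho(L)$. Since $s$ is regular, (5.3) gives
$$
\rho\le12T^2/\varepsilon^2\le g\le k.
$$
As $s$ is $i$-low, Lemmas 4.1 and 4.2 apply in $J_\beta$ on $[s,s+\rho]$. Since $\rho$ is a record time of $Y$, (4.2) shows that $s'=s+\rho$ is $i$-low.

Under the additional assumption, $\psi_{i+1}<\theta_t^-$ for all $t\in(s,s']$. Note that $2\alpha_{i+1}=\alpha_i+\alpha_i/3$. By (4.3), and by (5.2) with $\gamma=\alpha_i/3$,
$$
\langle X_{s'}-X_s,e_{\psi_{i+1}}\rangle\ge-h_{\beta+2\alpha_{i+1}}(Y_\rho)\ge\alpha_i(\varepsilon\rho-V)\ge\alpha_iT^2\ge1.\qquad\Box
$$

## Appendix C. On the number of disagreements

**Proof of Lemma 9.2 :** Let $\sigma_1$ be the first time $t\ge m_0$ which is $j$-low or at least $m$. Let $\sigma_{i+1}$ be the first such time $t\ge\sigma_i+N$. These are bounded stopping times. The $i$th block is $(\sigma_i,\sigma_i+N]$, and $Y^i$ is the wedge walk of type $(\beta,\alpha)$ driven by its $N$ proposals. The walks $Y^i$ are independent and identically distributed.

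Denote by $\nu^i$ the number of moves of $Y^i$, and define
$$
Ny_j=\mathbb E[\langle Y_N^1,e_\beta\rangle]\qquad\text{and}\qquad Np_j=\mathbb E[\nu^1].
$$
These numbers do not depend on $\beta$, $k$, $m_0$ or $m$. In addition, $\mathbb E[h_\beta(Y^1_N)]\le\alpha N$, because $\mathbb E[Z_N]=0$.

Call $u_t$ *ambiguous* if $\ell_t$ has two zeros in $J$. This has probability $\eta/\pi$. By (2.2), (5.4) and **(H.2)**, the following three properties hold outside an event of probability $C\exp(-cm/T^{10})$.

(i) For each of the sequences $\langle Y^i_N,e_\beta\rangle$, $h_\beta(Y^i_N)$ and $\nu^i$, all centred partial sums up to index $m/N$ are bounded in absolute value by $\alpha m$.

(ii) At most $2\eta m$ of the first $m$ proposals are ambiguous.

(iii) At most $C\sqrt\alpha\,m$ of the first $m$ proposals satisfy $|h_\beta(u_t)|\le\sqrt\alpha$.

We assume these properties and work on $\mathcal E$. Let $q\le m/N$ be the number of blocks contained in $[0,m]$. The $q+1$ waiting periods $[m_0,\sigma_1)$ and $[\sigma_i+N,\sigma_{i+1})$, $i\le q$, contain no $j$-low time. In each of them, all times except at most $g$ are late. Moreover, $m-\sigma_{q+1}<N$. Since $g/N\le\alpha$ and $N\le\alpha m$,
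$$
m-qN\le m_0+\Lambda_m+(q+1)g+N\le CR_m.\tag{C.1}
$$

We call one of the first $q$ blocks *good* if it contains no ambiguous proposal. By (ii), the other ones have total length at most $2\eta mN\le2\alpha m$. With (C.1), this shows that at most $CR_m$ of the first $m$ steps lie outside good blocks.

On a good block, Lemmas 4.1 and 4.2 apply in $J$, because $N\le k$ and $\sigma_i$ is $j$-low. Hence $h_\beta(d_t)\ge0$ throughout the block. Let $\mathcal A$ be the set of times in good blocks at which $X$ and the wedge walk take different decisions. For $t\in\mathcal A$, we have $d_t=\pm u_t$, so that $h_\beta(d_t)=|h_\beta(u_t)|$. Consequently,
$$
\sum_{t\in\mathcal A}|h_\beta(u_t)|=\sum_{i\text{ good}}h_\beta(Y^i_N)-\sum_{i\text{ good}}h_\beta(X_{\sigma_i+N}-X_{\sigma_i}).
$$
By (i) and (ii), the first sum on the right is at most $4\alpha m$. The second one differs from $h_\beta(X_m)$ by at most $CR_m$. The left-hand side is therefore at most $CR_m$, and (iii) yields
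$$
|\mathcal A|\le\frac{CR_m}{\sqrt\alpha}+C\sqrt\alpha\,m\le\frac{CR_m}{\sqrt\alpha}.
$$
It follows that
$$
\Bigl\|X_m-\sum_{i\le q}Y_N^i\Bigr\|+\Bigl|\nu_m-\sum_{i\le q}\nu^i\Bigr|\le2|\mathcal A|+CR_m\le\frac{CR_m}{\sqrt\alpha}.
$$
Combining this bound with (i) and (C.1), we obtain (9.3). $\Box$
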